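\documentclass[11pt,leqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{times}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Symmetry of polyharmonic ground states]{Radial symmetry of ground states of biharmonic and polyharmonic scalar field equations}
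\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ground state of
$$(-\Delta)^m u=g(u)\qquad\text{in }\R^N,\qquad m\geq 2,\quad N>2m,$$
is radially symmetric. The nonlinearity is of Berestycki--Lions type and its growth is restricted from one side only. The symmetry follows from a general theorem on local minimizers under one integral constraint, in which the nonlinear terms are arbitrary Borel functions. Consequently, all optimizers of the polyharmonic logarithmic Sobolev and Gagliardo--Nirenberg inequalities are radial if $N>2m$. The method also proves Rayleigh's conjecture on the clamped plate for all $N\geq5$ and the P\'olya--Szeg\H{o} buckling conjecture for all $N\geq 10$.
\end{abstract}

\maketitle

\section{Introduction}

Ground states of the scalar field equation $-\Delta u=g(u)$ exist under the general conditions of Berestycki and Lions \cite{BerestyckiLions}, and they are radially symmetric. For minimizers this can be shown by rearrangement or, for systems too, by reflecting half of the function in a hyperplane \cite{Lopes,Maris,BJM}. Neither operation preserves $H^2(\R^N)$. Ground states of fourth order equations may also change sign, so the method of moving planes is not available in general. The aim of this paper is to prove symmetry nevertheless, for the equation
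\begin{equation}\label{eq}
(-\Delta)^m u=g(u)\qquad\text{in }\R^N .
\end{equation}

Throughout, $m\geq2$ is an integer, $N>2m$ and $2^*:=\frac{2N}{N-2m}$. Let $\nabla^ju$ be the tensor of all derivatives of order $j$ and put
$$T_j(u):=\int_{\R^N}|\nabla^j u|^2\,dx=\int_{\R^N}|\xi|^{2j}|\widehat u|^2\,d\xi,$$
so that $T_2(u)=\int_{\R^N}|\Delta u|^2\,dx$. For $1\leq j\leq m$, the space $\cD^{j,2}(\R^N)$ is the completion of $C_0^\infty(\R^N)$ in the norm $T_j^{1/2}$, and $T_j(\cdot,\cdot)$ is its scalar product. A function $u\in\cD^{m,2}(\R^N)$ is a {\em weak solution} to \eqref{eq} if $g(u)\in L^1_{\rm loc}(\R^N)$ and $T_m(u,v)=\int_{\R^N}g(u)v\,dx$ for all $v\in C_0^\infty(\R^N)$.

Let $g:\R\to\R$ be continuous and $G(s):=\int_0^sg(t)\,dt$. We assume:
\begin{itemize}
\item[$(g0)$] $sg(s)\leq c(1+|s|^{2^*})$ for some $c>0$ and all $s\in\R$,
\item[$(g1)$] $\limsup_{s\to0}G(s)/|s|^{2^*}\leq0$,
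\item[$(g2)$] $G(\xi_0)>0$ for some $\xi_0\in\R$,
\item[$(g3)$] $\limsup_{|s|\to\infty}G(s)/|s|^{2^*}\leq0$.
\end{itemize}
The action and the Poho\v{z}aev manifold are
\begin{align*}
J(u)&:=\frac12T_m(u)-\int_{\R^N}G(u)\,dx,\\
\cM&:=\Big\{u\in\cD^{m,2}(\R^N)\setminus\{0\}:\ G(u)\in L^1(\R^N),\ T_m(u)=2^*\int_{\R^N}G(u)\,dx\Big\}.
\end{align*}
As in \cite{MS}, a {\em ground state} is a weak solution $u\in\cM$ with $J(u)=\inf_\cM J$.

Mederski and Siemianowski \cite[Theorem 1.3]{MS} proved that a ground state exists if $m=2$, and Cannone, Cingolani and Mederski \cite{CCM} extended this to every $m\geq 2$. Both papers assume the two-sided bound $|g(s)|\leq c(1+|s|^{2^*-1})$, and they impose $(g1)$ and $(g3)$ on a majorant $G_+$ of $G$. Under the two-sided bound, $\cM$ contains all nontrivial solutions with $G(u)\in L^1(\R^N)$, so ground states are the solutions of least action. These existence theorems give no information on symmetry. Our main result is the following.

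\begin{theorem}\label{th:main}
Let $m\geq2$, $N>2m$ and let $(g0)$--$(g3)$ hold. Then $\inf_\cM J$ is positive and attained, and every minimizer is a ground state of \eqref{eq}. Every ground state is radially symmetric about some point $x_0\in\R^N$ and belongs to $C^{2m}(\R^N\setminus\{x_0\})$.
\end{theorem}

This covers all dimensions and all nonlinearities of \cite{MS,CCM}, and it allows defocusing terms of arbitrary growth. Condition $(g0)$ is used only to show that the equation holds across $x_0$.

To our knowledge, symmetry was known only for nonlinearities of a special structure. One such case is that of equations which reduce to a cooperative system or to an integral equation with a positive kernel, see e.g. \cite{BCSN}. For $g(u)=|u|^{p-2}u-u$, Boulenger and Lenzmann \cite{BoulengerLenzmann} pointed out the problem and introduced a rearrangement in Fourier space. With this tool Lenzmann and Sok \cite{LenzmannSok} proved symmetry in every dimension and for every order, provided that $p$ is an even integer. If $m=2$ and $N\geq8$, no even $p>2$ is subcritical. A different symmetrization on the ball, suited to exponents $p<2$, is due to Ignat, Nahon and Nguyen \cite{INN}.

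The symmetry in Theorem \ref{th:main} does not depend on any property of $g$. Let $K\geq1$, let $a_1,\dots,a_{m-1}\geq0$, $a_m=1$, and let $\cH$ be the space of maps $u:\R^N\to\R^K$ whose components lie in $\cD^{j,2}(\R^N)$ whenever $a_j>0$, with the norm $(\sum_ja_jT_j)^{1/2}$. For $F,G:\R^K\to\R$ and $\lambda\in\R$ we set
$$E(u):=\sum_{j=1}^ma_jT_j(u)+\int_{\R^N}F(u)\,dx,\qquad
\cA_\lambda:=\Big\{u\in\cH:\ F(u),G(u)\in L^1(\R^N),\ \int_{\R^N}G(u)\,dx=\lambda\Big\}.$$

\begin{theorem}\label{th:sym}
Let $m\geq2$, $N>2m$, $\lambda\neq0$, and let $F,G$ be any Borel functions. Every local minimizer of $E$ on $\cA_\lambda$, in the topology of $\cH$, is radially symmetric about some point.
\end{theorem}

This is a higher order counterpart of the theorem of Mari\c{s} \cite{Maris} on global minimizers of first order functionals with one constraint. It applies, for instance, to minimizers of $\int_{\R^N}(|\Delta u|^2+\beta|\nabla u|^2+\alpha|u|^2)\,dx$ with prescribed $L^p$-norm, for $N\geq5$ and all $\beta\geq0$. The sign condition on the $a_j$ cannot be omitted, since Lenzmann and Weth \cite{LenzmannWeth} found nonradial minimizers for some $\beta<0$.

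Next we consider the logarithmic Sobolev inequality
\begin{equation}\label{eq:log}
\int_{\R^N}|u|^2\log|u|\,dx\leq\frac{N}{4m}\log\big(C_{N,m}T_m(u)\big),\qquad u\in H^m(\R^N),\quad\|u\|_2=1,
\end{equation}
whose best constant is attained by \cite[Theorem 1.4]{MS} and \cite{CCM}. We also consider the Gagliardo--Nirenberg inequalities
\begin{equation}\label{eq:GN}
\|u\|_p\leq C_{N,m,p,q}\,T_m(u)^{\vartheta/2}\|u\|_q^{1-\vartheta},\qquad u\in\cD^{m,2}(\R^N)\cap L^q(\R^N),
\end{equation}
where $0<q<p<2^*$ and $\frac1p=\frac{\vartheta}{2^*}+\frac{1-\vartheta}{q}$.

\begin{theorem}\label{th:ineq}
Let $m\geq2$ and $N>2m$. Every real or complex valued optimizer of \eqref{eq:log} or \eqref{eq:GN} is radially symmetric about some point.
\end{theorem}

Since $G$ may be discontinuous in Theorem \ref{th:sym}, the constraint may prescribe the volume of $\{u\neq0\}$. This leads to two classical problems. For an open set $\Om\subset\R^N$ of finite positive measure, let
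$$\Gamma_m(\Om):=\inf_{u\in H^m_0(\Om)\setminus\{0\}}\frac{T_m(u)}{\|u\|_2^2},\qquad
\Lambda(\Om):=\inf_{u\in H^2_0(\Om)\setminus\{0\}}\frac{T_2(u)}{T_1(u)},$$
and let $\Om^*$ be a ball with $|\Om^*|=|\Om|$.

\begin{theorem}\label{th:plate}
{\rm (a)} If $m\geq2$ and $N>2m$, then $\Gamma_m(\Om)\geq\Gamma_m(\Om^*)$.

{\rm (b)} If $N\geq10$, then $\Lambda(\Om)\geq\Lambda(\Om^*)$.

\noindent In both cases equality implies that $\Om$ is a ball up to a set of measure zero.
\end{theorem}

For $m=2$, the inequality in (a) is Rayleigh's conjecture on the clamped plate. It was proved by Nadirashvili \cite{Nadirashvili} for $N=2$ and by Ashbaugh and Benguria \cite{AshbaughBenguria} for $N=2,3$. The cases $N=4,5$ are treated in the recent preprints of Suragan \cite{Suragan} and of Dai, Sun and Zhang \cite{DSZ1}. The inequality in (b) is the buckling conjecture of P\'olya and Szeg\H{o} \cite{PolyaSzego}. Dai, Sun and Zhang \cite{DSZ2}, building on a planar argument of Tang and Zhang, obtain it for $2\leq N\leq47$ and show that their calibration fails for $N\geq48$. Non-sharp bounds for both problems in all dimensions are given in \cite{AshbaughLaugesen}. Theorem \ref{th:plate} supplies all the dimensions that these works leave open, and its proof does not use them.

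Let us describe the method. We deform a minimizer by the conformal flows of all the spheres centred at one point, and we add up the second variations along $N$ such flows. The nonlinear terms drop out of the sum, whereas $T_m$ contributes a negative amount unless the minimizer is radial. The centre is chosen so that the flows preserve the constraint to first order. Summing second variations over conformal fields of a sphere is an idea of Lawson and Simons \cite{LawsonSimons}, applied to harmonic maps by Xin \cite{Xin}. The choice of the centre follows Weinberger \cite{Weinberger} and Hersch \cite{Hersch}. Frank and Lieb \cite{FrankLieb} combined a second variation with a centre of mass condition to find sharp constants in conformally invariant inequalities. What we add is the use of these flows on concentric spheres in a translation invariant problem, and the inequality of Proposition \ref{prop:key}.

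We do not settle the symmetry for $2\leq N\leq2m$, where that inequality has the wrong sign; see \cite{ArkoudisSmyrnelis} for existence when $m=2$ and $N=4$. The uniqueness of optimizers of \eqref{eq:log} and the value of $C_{N,m}$ are not determined here either.

Section \ref{sec:inner} contains the computation of the second variation, and Theorem \ref{th:sym} is deduced from it in Section \ref{sec:sym}. Theorem \ref{th:main} is proved in Section \ref{sec:main} and Theorem \ref{th:ineq} in Section \ref{sec:ineq}. Section \ref{sec:plate} deals with clamped plates.

\section{Inner variations}\label{sec:inner}

In this section $1\leq j\leq m$, so that $N\geq2j+1$. We use the Sobolev embedding $\cD^{j,2}(\R^N)\subset L^{2N/(N-2j)}(\R^N)$, the Hardy--Rellich inequality
\begin{equation}\label{eq:Hardy}
\sum_{k=0}^j\int_{\R^N}|x|^{2k-2j}|\nabla^ku|^2\,dx\leq CT_j(u),\qquad u\in\cD^{j,2}(\R^N),
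\end{equation}
and the density of $C_0^\infty(\R^N\setminus\{0\})$ in $\cD^{j,2}(\R^N)$.

We call a smooth vector field $X$ on $\R^N\setminus\{0\}$ {\em admissible} if $|\nabla^kX(x)|\leq C_k|x|^{1-k}$ for every $k\geq0$. We write $Xu:=X\cdot\nabla u$.

\begin{lemma}\label{lem:flow}
Let $X$ be admissible with flow $\Phi_t$, and let $|t|\leq1$.

{\rm (i)} For $u\in\cD^{j,2}(\R^N)$, the curve $t\mapsto u\circ\Phi_t$ is continuous in $\cD^{j,2}(\R^N)$ and $t\mapsto T_j(u\circ\Phi_t)$ is smooth. Each derivative of this function is a quadratic form in $u$, bounded on $\cD^{j,2}(\R^N)$ uniformly in $t$. Moreover,
\begin{equation}\label{eq:first}
\frac{d}{dt}\Big|_{t=0}T_j(u\circ\Phi_t)=\int_{\R^N}\Big(2\nabla^ju\cdot[\nabla^j,X]u-|\nabla^ju|^2\dv X\Big)\,dx .
\end{equation}

{\rm (ii)} For $f\in L^1(\R^N)$, the function $I(t):=\int_{\R^N}f\circ\Phi_t\,dx$ is smooth, $|I^{(l)}(t)|\leq C_l\|f\|_1$, and
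$$I'(0)=-\int_{\R^N}f\dv X\,dx,\qquad I''(0)=\int_{\R^N}f\dv(X\dv X)\,dx.$$
\end{lemma}

\begin{proof}
Gronwall's inequality, applied to the flow equation and to its derivatives, shows that $\Phi_t$ is a diffeomorphism of $\R^N\setminus\{0\}$, that $|\Phi_t(x)|$ is comparable to $|x|$, and that $|\partial_t^l\nabla^k\Phi_t(x)|\leq C_{k,l}|x|^{1-k}$. For $u\in C_0^\infty(\R^N\setminus\{0\})$, the chain rule and a change of variables give
$$T_j(u\circ\Phi_t)=\sum_{1\leq|\alpha|,|\beta|\leq j}\int_{\R^N}c_{\alpha\beta}(t,x)\,\partial^\alpha u\,\partial^\beta u\,dx,\qquad|\partial_t^lc_{\alpha\beta}(t,x)|\leq C_l|x|^{|\alpha|+|\beta|-2j}.$$
By \eqref{eq:Hardy} and density, the maps $u\mapsto u\circ\Phi_t$ are uniformly bounded on $\cD^{j,2}(\R^N)$, the formula holds on the whole space, and it can be differentiated under the integral sign. Continuity in $t$ and \eqref{eq:first} are clear for $u\in C_0^\infty(\R^N\setminus\{0\})$, the latter by an integration by parts, and they extend by density.

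For (ii), write $I(t)=\int_{\R^N}f\det D\Phi_{-t}\,dx$ and use $\partial_t\det D\Phi_t=((\dv X)\circ\Phi_t)\det D\Phi_t$.
\end{proof}

Let $x=r\omega$ with $r>0$ and $\omega\in\Sp$. The fields that we shall use are
$$X_i(x):=r(e_i-\omega_i\omega),\qquad i=1,\dots,N.$$
They are admissible, and we denote their flows by $\Phi^i_t$. They act on the variable $\omega$ only: $X_iu=\nabla_S\omega_i\cdot\nabla_Su$, where $\nabla_S$ is the gradient on $\Sp$. Since $\sum_i\omega_iX_i=0$, we have
\begin{equation}\label{eq:X}
\dv X_i=-(N-1)\omega_i,\qquad\sum_{i=1}^NX_i\dv X_i=0,\qquad\sum_{i=1}^NX_i^2=\Delta_S.
\end{equation}
With $\Om_{ik}:=x_i\partial_k-x_k\partial_i$ we also have $|\nabla_Su|^2=\sum_i(X_iu)^2=\sum_{i<k}(\Om_{ik}u)^2$. Define
$$\cQ_j(u):=\sum_{i=1}^N\frac{d^2}{dt^2}\Big|_{t=0}T_j(u\circ\Phi^i_t).$$

\begin{proposition}\label{prop:key}
Let $u\in\cD^{j,2}(\R^N)$. Then
\begin{align}
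\cQ_1(u)&=-2(N-3)\int_{\R^N}\frac{|\nabla_Su|^2}{|x|^2}\,dx&&\text{if }j=1,\label{eq:Q1}\\
\cQ_j(u)&\leq-2\int_{\R^N}\frac{|\nabla_Su|^2}{|x|^{2j}}\,dx&&\text{if }2\leq j\leq m,\label{eq:Qj}\\
\cQ_2(u)&\leq-4(N-5)\sum_{i<k}T_1\big(|x|^{-1}\Om_{ik}u\big)&&\text{if }j=2.\label{eq:Q2}
\end{align}
\end{proposition}

The proof needs two lemmas. Let $\Pi_\ell$ be the orthogonal projection of $L^2(\Sp)$ onto the spherical harmonics of degree $\ell$, let $\|\cdot\|_S$ and $\langle\cdot,\cdot\rangle_S$ be the norm and the scalar product of $L^2(\Sp)$, and put
$$\mu_\ell:=\ell(\ell+N-2),\qquad y_\ell:=\ell+\tfrac{N-2}{2}.$$

\begin{lemma}\label{lem:harm}
If $f\in C^\infty(\Sp)$ and $(P_\ell)$ is a real sequence of polynomial growth, then
$$\sum_{i=1}^N\sum_{\ell\geq0}P_\ell\|\Pi_\ell X_if\|_S^2=\sum_{\ell\geq1}\mu_\ell\,\frac{\ell P_{\ell+1}+(\ell+N-2)P_{\ell-1}}{2\ell+N-2}\,\|\Pi_\ell f\|_S^2 .$$
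\end{lemma}

\begin{proof}
Let $Y$ be a homogeneous harmonic polynomial of degree $\ell\geq1$. The polynomial $Y_i^+:=x_iY-\frac{|x|^2}{2\ell+N-2}\partial_iY$ is harmonic of degree $\ell+1$, and on $\Sp$
$$X_iY=\partial_iY-\ell\omega_iY=\frac{\ell+N-2}{2\ell+N-2}\,\partial_iY-\ell Y_i^+.$$
Since $\sum_i\|\partial_iY\|_S^2=(\ell^2+\mu_\ell)\|Y\|_S^2$ and $\sum_i\|X_iY\|_S^2=\mu_\ell\|Y\|_S^2$, we get
$$\sum_i\|\Pi_{\ell-1}X_iY\|_S^2=\mu_\ell\frac{\ell+N-2}{2\ell+N-2}\|Y\|_S^2,\qquad
\sum_i\|\Pi_{\ell+1}X_iY\|_S^2=\mu_\ell\frac{\ell}{2\ell+N-2}\|Y\|_S^2.$$
Cross terms can occur only between $Y$ and a homogeneous harmonic polynomial $Z$ of degree $\ell+2$. They vanish, because
$\sum_i\langle Y_i^+,\partial_iZ\rangle_S=\sum_i\langle\omega_iY,\partial_iZ\rangle_S=(\ell+2)\langle Y,Z\rangle_S=0$.
\end{proof}

For real $y$ and $\tau$ we set $\rho:=y^2+\tau^2$, $p_0:=1$ and
$$p_j(y,\tau):=\prod_{k=0}^{j-1}\big((y+j-1-2k)^2+\tau^2\big),\qquad d_j:=p_j-\big(\rho-j(j-1)\big)p_{j-1}.$$

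\begin{lemma}\label{lem:alg}
We have $d_1=0$, and $d_j\geq1$ if $j\geq2$ and $y\geq j$.
\end{lemma}

\begin{proof}
Put $b_j:=\rho-j(j-1)$, $q:=1+4\tau^2$ and
$$f_j:=\big((y+j)^2+\tau^2\big)\big((y-j)^2+\tau^2\big)=(\rho-j^2)^2+4j^2\tau^2=b_jb_{j+1}+j^2q.$$
Clearly $d_1=0$. From $p_{j+1}=f_jp_{j-1}$ and $p_j=b_jp_{j-1}+d_j$ we obtain
$$d_{j+1}=j^2q\,p_{j-1}-b_{j+1}d_j,\qquad j\geq1.$$
In particular $d_2=q\geq1$. Using this relation twice, we find
\begin{align*}
d_{j+2}&=(j+1)^2q\,(b_jp_{j-1}+d_j)-b_{j+2}\big(j^2q\,p_{j-1}-b_{j+1}d_j\big)\\
&=f_{j+1}d_j+(2j+1)\big(\rho+j(j+1)\big)q\,p_{j-1}.
\end{align*}
By induction every $d_j$ is nonnegative. If $y\geq j+2$, then $p_{j-1}\geq1$, and the last formula gives $d_{j+2}\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lem:flow} and \eqref{eq:Hardy}, both sides of \eqref{eq:Q1}--\eqref{eq:Q2} are bounded quadratic forms on $\cD^{j,2}(\R^N)$. Hence we may assume that $u\in C_0^\infty(\R^N\setminus\{0\})$. Then, by \eqref{eq:X},
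\begin{equation}\label{eq:second}
\cQ_j(u)=2\sum_{i=1}^NT_j(X_iu)+2T_j(u,\Delta_Su).
\end{equation}

We diagonalize $T_j$ by the Mellin transform, as in \cite{Yafaev}. If $Y$ is a spherical harmonic of degree $\ell$ and $z\in\mathbb C$, then
$$-\Delta(r^zY)=\Big(y_\ell^2-\big(z+\tfrac{N-2}{2}\big)^2\Big)r^{z-2}Y.$$
Take $z=j-\frac N2+\mathrm{i}\tau$ and iterate. The numbers $c_k:=j-1-2k$, $0\leq k<j$, are placed symmetrically about $0$, so
$$(-\Delta)^j(r^zY)=\prod_{k=0}^{j-1}\big(y_\ell^2-(c_k+\mathrm{i}\tau)^2\big)\,r^{z-2j}Y=p_j(y_\ell,\tau)\,r^{z-2j}Y.$$
Let $\vp(s,\omega):=e^{(N-2j)s/2}u(e^s\omega)$, and let $\widehat\vp(\tau)\in C^\infty(\Sp)$ be its unitary Fourier transform in $s$. Plancherel's theorem yields
\begin{equation}\label{eq:Mellin}
T_j(u)=\sum_{\ell\geq0}\int_\R p_j(y_\ell,\tau)\|\Pi_\ell\widehat\vp(\tau)\|_S^2\,d\tau,\qquad
\int_{\R^N}\frac{|\nabla_Su|^2}{|x|^{2j}}\,dx=\sum_{\ell\geq1}\mu_\ell\int_\R\|\Pi_\ell\widehat\vp(\tau)\|_S^2\,d\tau.
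\end{equation}

The map $u\mapsto\widehat\vp$ commutes with $X_i$ and $\Delta_S$. For fixed $\tau$ we apply Lemma \ref{lem:harm} with $P_\ell=p_j(y_\ell,\tau)$. Since $p_j(y\pm1,\tau)=\big((y\pm j)^2+\tau^2\big)p_{j-1}(y,\tau)$, we have at $y=y_\ell$
$$\frac{\ell P_{\ell+1}+(\ell+N-2)P_{\ell-1}}{2\ell+N-2}=\big(\rho+j^2-j(N-2)\big)p_{j-1}=p_j-d_j-j(N-2j-1)p_{j-1}.$$
Thus \eqref{eq:second} becomes
\begin{equation}\label{eq:exact}
\cQ_j(u)=-2\sum_{\ell\geq1}\mu_\ell\int_\R\big[d_j+j(N-2j-1)p_{j-1}\big](y_\ell,\tau)\,\|\Pi_\ell\widehat\vp(\tau)\|_S^2\,d\tau .
\end{equation}
For $j=1$ the bracket equals $N-3$. For $j\geq2$ it is at least $1$ by Lemma \ref{lem:alg}, because $N\geq2j+1$ and $y_\ell\geq N/2>j$. This proves \eqref{eq:Q1} and \eqref{eq:Qj}.

For $j=2$ the bracket is at least $2(N-5)p_1$. If $\psi=|x|^{-1}\Om_{ik}u$, then $e^{(N-2)s/2}\psi(e^s\omega)=\Om_{ik}\vp(s,\omega)$. The operators $\Om_{ik}$ commute with $\Pi_\ell$, and $\sum_{i<k}\|\Om_{ik}\Pi_\ell f\|_S^2=\mu_\ell\|\Pi_\ell f\|_S^2$. So \eqref{eq:Mellin}, applied to $T_1(\psi)$, gives
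$$\sum_{i<k}T_1\big(|x|^{-1}\Om_{ik}u\big)=\sum_{\ell\geq1}\mu_\ell\int_\R p_1(y_\ell,\tau)\|\Pi_\ell\widehat\vp(\tau)\|_S^2\,d\tau,$$
and \eqref{eq:Q2} follows.
\end{proof}

The restriction $N>2j$ is essential in this argument. For example, if $j=2$ and $N=4$, the bracket in \eqref{eq:exact} equals $1+2\tau^2-2y_\ell^2$, which changes sign.

\section{Symmetry and proof of Theorem \ref{th:sym}}\label{sec:sym}

We first choose the centre.

\begin{lemma}\label{lem:centre}
If $f\in L^1(\R^N)$ and $\int_{\R^N}f\,dx\neq0$, then there is $x_0\in\R^N$ such that
$$\int_{\R^N}f(x)\frac{x-x_0}{|x-x_0|}\,dx=0.$$
\end{lemma}

\begin{proof}
We may assume that $\int_{\R^N}f\,dx>0$. By dominated convergence, the field $W(y):=\int_{\R^N}f(x)\frac{x-y}{|x-y|}\,dx$ is continuous and $W(y)\cdot y/|y|\to-\int_{\R^N}f\,dx$ as $|y|\to\infty$. So $W$ points inwards on a large sphere, and it has a zero by Brouwer's theorem.
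\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sym}]
Let $u$ be a local minimizer. By Lemma \ref{lem:centre} we can translate it so that $\int_{\R^N}G(u)\omega_i\,dx=0$ for all $i$. Put
$$u_t^i:=u\circ\Phi_t^i,\qquad v_i(t):=\int_{\R^N}G(u^i_t)\,dx,\qquad h_i(t):=\int_{\R^N}F(u^i_t)\,dx.$$
By Lemma \ref{lem:flow}(ii) and \eqref{eq:X}, the functions $v_i$ and $h_i$ are smooth and
\begin{equation}\label{eq:v}
v_i(0)=\lambda,\qquad v_i'(0)=0,\qquad\sum_{i=1}^Nv_i''(0)=0,\qquad\sum_{i=1}^Nh_i''(0)=0.
\end{equation}
For small $|t|$ let $\kappa_i(t):=\lambda/v_i(t)>0$ and $w^i_t:=u^i_t(\kappa_i(t)^{-1/N}\,\cdot)$. Then $w^i_t\in\cA_\lambda$, and $w_t^i\to u$ in $\cH$ as $t\to0$. Therefore the smooth function
$$E_i(t):=E(w_t^i)=\sum_{j=1}^ma_j\kappa_i(t)^{1-2j/N}T_j(u^i_t)+\kappa_i(t)h_i(t)$$
has a local minimum at $0$. Since $\kappa_i(0)=1$, $\kappa_i'(0)=0$ and $\kappa_i''(0)=-v_i''(0)/\lambda$, we get
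$$0\leq E_i''(0)=\sum_{j=1}^ma_j\frac{d^2}{dt^2}\Big|_{t=0}T_j(u_t^i)+h_i''(0)-\frac{v_i''(0)}{\lambda}\Big(\sum_{j=1}^ma_j\big(1-\tfrac{2j}{N}\big)T_j(u)+\int_{\R^N}F(u)\,dx\Big).$$
The last parenthesis does not depend on $i$. We sum over $i$, use \eqref{eq:v}, and apply Proposition \ref{prop:key} to each component of $u$. This gives
$$0\leq\sum_{j=1}^ma_j\cQ_j(u)\leq-2\int_{\R^N}\frac{|\nabla_Su|^2}{|x|^{2m}}\,dx.$$
Hence $\nabla_Su=0$ almost everywhere, and $u$ is radial.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We need a version of the translation lemma of Lieb \cite{Lieb}, cf. \cite{BrezisLieb} and \cite[Section 4]{MS}.

\begin{lemma}\label{lem:Lieb}
Let $(u_n)$ be bounded in $\cD^{m,2}(\R^N)$, and suppose that $|\{|u_n|>\delta\}|\geq c$ for some $\delta,c>0$. Then there are $y_n\in\R^N$ such that a subsequence of $u_n(\cdot+y_n)$ converges weakly and almost everywhere to some $u\neq0$.
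\end{lemma}

\begin{proof}
Let $\eta$ be a real Schwartz function such that convolution with $\eta$ is a Fourier multiplier with values in $[0,1]$, equal to $1$ on $\{|\xi|\leq L\}$. Then $\|u_n-\eta*u_n\|_2^2\leq L^{-2m}T_m(u_n)$. For a large fixed $L$ we get $|\{|u_n-\eta*u_n|>\delta/2\}|<c$ for all $n$, so there are $y_n$ with $|\eta*u_n(y_n)|\geq\delta/2$. As $w\mapsto\eta*w(0)$ is a bounded linear functional on $L^{2^*}(\R^N)$, no weak limit of $u_n(\cdot+y_n)$ vanishes. Convergence almost everywhere follows from Rellich's theorem.
\end{proof}

Write $V(w):=\int_{\R^N}G(w)\,dx$, $\theta:=2/2^*=1-2m/N$ and
$$S:=\inf\big\{T_m(w):\ w\in\cD^{m,2}(\R^N),\ G(w)\in L^1(\R^N),\ V(w)=1\big\}.$$
Fix $\zeta\in C_0^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$. The next proof adapts the strategy of \cite{BrezisLieb,MS}, where the weak limit is shown to satisfy a Poho\v{z}aev relation. We derive this relation from inner variations, so no lower bound on $G$ is needed.

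\begin{lemma}\label{lem:S}
If $(g1)$--$(g3)$ hold, then $0<S<\infty$ and $S$ is attained.
\end{lemma}

\begin{proof}
A test function equal to $\xi_0$ on $B_R$, bounded by $|\xi_0|$ and vanishing outside $B_{R+1}$, satisfies $V>0$ for large $R$. After a dilation we see that $S<\infty$. By $(g1)$ and $(g3)$, for every $\eps>0$ there are $\delta,C_\eps>0$ such that
\begin{equation}\label{eq:G}
G(s)\leq\eps|s|^{2^*}+C_\eps\chi_{\{|s|>\delta\}},\qquad s\in\R.
\end{equation}
In particular $G(s)\leq C|s|^{2^*}$, so $S>0$ by the Sobolev inequality. By scaling,
\begin{equation}\label{eq:S}
T_m(w)\geq S\,V(w)^\theta\qquad\text{whenever }G(w)\in L^1(\R^N)\text{ and }V(w)>0.
\end{equation}

Let $V(u_n)=1$ and $T_m(u_n)\to S$. Then $\|G(u_n)\|_1\leq2\int_{\R^N}\max\{G(u_n),0\}\,dx$ is bounded. By \eqref{eq:G} with a small $\eps$, Lemma \ref{lem:Lieb} applies. So we may assume that $u_n\to u\neq0$ weakly and almost everywhere. Fatou's lemma gives $G(u)\in L^1(\R^N)$. Applying it to $\eps|u_n|^{2^*}+C_\eps-G(u_n)\geq0$ and letting $\eps\to0$, we also get
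\begin{equation}\label{eq:Fatou}
\limsup_{n\to\infty}\int_{B_R}G(u_n)\,dx\leq\int_{B_R}G(u)\,dx,\qquad R>0.
\end{equation}

Fix $R>0$, let $\Phi_t$ be the flow of the admissible field $X(x)=\zeta(x/R)x$, and put
$$h_n(t):=T_m(u_n\circ\Phi_t)-S\,V(u_n\circ\Phi_t)^\theta.$$
By Lemma \ref{lem:flow} and \eqref{eq:S}, on an interval $|t|\leq t_0$ independent of $n$ we have $h_n\geq0$ and $|h_n''|\leq C$. Since $h_n(0)\to0$, it follows that $h_n'(0)\to0$. On $B_R$ we have $[\nabla^m,X]=m\nabla^m$ and $\dv X=N$. Hence \eqref{eq:first} and $N\theta=N-2m$ give
$$\Big|h_n'(0)+(N-2m)\int_{B_R}\big(|\nabla^mu_n|^2-SG(u_n)\big)\,dx\Big|\leq C\int_{B_{2R}\setminus B_R}e_n\,dx,$$
where $C$ is independent of $n$ and $R$, and
$$e_n:=|G(u_n)|+\sum_{k=1}^m|x|^{2k-2m}|\nabla^ku_n|^2.$$
By \eqref{eq:Hardy}, $(e_n)$ is bounded in $L^1(\R^N)$. So the numbers $\eps_l:=\liminf_n\int_{B_{2^{l+1}}\setminus B_{2^l}}e_n\,dx$ are summable. Weak lower semicontinuity and \eqref{eq:Fatou} yield
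$$\int_{B_{2^l}}|\nabla^mu|^2\,dx\leq S\int_{B_{2^l}}G(u)\,dx+C\eps_l,$$
and letting $l\to\infty$ we obtain $0<T_m(u)\leq SV(u)$. Together with \eqref{eq:S} this gives $V(u)\geq1$. Since $T_m(u)\leq S$, \eqref{eq:S} forces $V(u)=1$ and $T_m(u)=S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $u\in\cM$, then $J(u)=\frac mNT_m(u)$ and \eqref{eq:S} reads $T_m(u)^{2m/N}\geq S(2^*)^{-\theta}$. Every $w$ with $V(w)>0$ has a dilation in $\cM$, and equality in \eqref{eq:S} is invariant under dilations. By Lemma \ref{lem:S}, therefore,
$$\inf_\cM J=\frac mN\big(S(2^*)^{-\theta}\big)^{N/(2m)}>0$$
is attained, and the minimizers are exactly those $u\in\cM$ which give equality in \eqref{eq:S}.

Let $u$ be a minimizer. It minimizes $T_m$ under the constraint $V=V(u)>0$. By Theorem \ref{th:sym} it is radial after a translation. Its profile lies in $H^m_{\rm loc}(0,\infty)$, so $u$ is continuous in $\R^N\setminus\{0\}$. If $v\in\cD^{m,2}(\R^N)$ is bounded and has compact support in $\R^N\setminus\{0\}$, then $t\mapsto V(u+tv)$ is differentiable. The function $T_m(u+tv)-SV(u+tv)^\theta$ has a local minimum at $t=0$, and $\theta SV(u)^{\theta-1}=\theta\,2^*=2$. Hence
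\begin{equation}\label{eq:EL}
T_m(u,v)=\int_{\R^N}g(u)v\,dx.
\end{equation}
So the profile solves, in the sense of distributions, a linear ordinary differential equation of order $2m$ with smooth coefficients and a continuous right-hand side. Thus $u\in C^{2m}(\R^N\setminus\{0\})$.

It remains to show that the equation holds across the origin. Let $\chi_\eps:=1-\zeta(\cdot/\eps)$. By \eqref{eq:Hardy}, the functions $\zeta\chi_\eps u$ are bounded in $\cD^{m,2}(\R^N)$ as $\eps\to0$. By \eqref{eq:EL}, the integrals $\int_{\R^N}g(u)u\,\zeta\chi_\eps\,dx$ are bounded as well. In view of $(g0)$ we can apply Fatou's lemma to $\big(c(1+|u|^{2^*})-g(u)u\big)\zeta\chi_\eps\geq0$, and we get $g(u)u\in L^1(B_1)$. As $|g(s)|\leq C+|sg(s)|$, we conclude that $g(u)\in L^1_{\rm loc}(\R^N)$. Finally, if $v\in C_0^\infty(\R^N)$, then $T_m(v-\chi_\eps v)=O(\eps^{N-2m})$. Testing \eqref{eq:EL} with $\chi_\eps v$ and letting $\eps\to0$ shows that $u$ is a weak solution.
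\end{proof}

\section{Logarithmic and Gagliardo--Nirenberg inequalities}\label{sec:ineq}

\begin{proof}[Proof of Theorem \ref{th:ineq}]
We identify $\mathbb C$ with $\R^2$. Let $u$ be an optimizer of \eqref{eq:log}. Then $|u|^2\log|u|\in L^1(\R^N)$, because the positive part is integrable by the Sobolev inequality and the integral is finite. If $w\in H^m(\R^N)$, $\|w\|_2=1$ and $|w|^2\log|w|\in L^1(\R^N)$, then
$$\int_{\R^N}|w|^2\log|w|\,dx-\int_{\R^N}|u|^2\log|u|\,dx\leq\frac{N}{4m}\log\frac{T_m(w)}{T_m(u)}\leq\frac{N}{4m}\Big(\frac{T_m(w)}{T_m(u)}-1\Big).$$
So Theorem \ref{th:sym} applies with $a_1=\dots=a_{m-1}=0$, $F(s)=-\frac{4m}{N}T_m(u)|s|^2\log|s|$ and $G(s)=|s|^2$.

Now let $u\neq0$ be an optimizer of \eqref{eq:GN}. If $w\in\cD^{m,2}(\R^N)\cap L^q(\R^N)$ and $\|w\|_p=\|u\|_p$, then
$$0\leq\frac\vartheta2\log\frac{T_m(w)}{T_m(u)}+\frac{1-\vartheta}{q}\log\frac{\|w\|_q^q}{\|u\|_q^q}
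\leq\frac\vartheta2\Big(\frac{T_m(w)}{T_m(u)}-1\Big)+\frac{1-\vartheta}{q}\Big(\frac{\|w\|_q^q}{\|u\|_q^q}-1\Big).$$
Hence Theorem \ref{th:sym} applies with $F(s)=c|s|^q$, for a suitable $c>0$, and $G(s)=|s|^p$.
\end{proof}

\section{Clamped plates and proof of Theorem \ref{th:plate}}\label{sec:plate}

We treat the two parts together. In case (a) let $k=0$ and $T_0(u):=\|u\|_2^2$. In case (b) let $m=2$ and $k=1$. Put $M(u):=|\{u\neq0\}|$, $\gamma:=2(m-k)/N$ and
$$\cR(u):=\frac{T_m(u)}{T_k(u)}M(u)^\gamma,\qquad\cR_*:=\inf\big\{\cR(u):\ u\in H^m(\R^N),\ 0<M(u)<\infty\big\}.$$
The quotient $\cR$ is invariant under translations, dilations and multiplication by nonzero constants.

\begin{lemma}\label{lem:Rex}
The infimum $\cR_*$ is attained. In particular $\cR_*>0$.
\end{lemma}

\begin{proof}
Take a minimizing sequence with $M(u_n)=T_k(u_n)=1$. It is bounded in $H^m(\R^N)$ by the H\"older and Sobolev inequalities. Moreover $\|u_n\|_2\geq c>0$; in case (b) this follows from $T_1^2\leq T_0T_2$. Since
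$$\|u_n\|_2^2\leq\delta^2+|\{|u_n|>\delta\}|^{2m/N}\|u_n\|_{2^*}^2,$$
Lemma \ref{lem:Lieb} applies. We may thus assume that $u_n\to u\neq0$ weakly in $H^m(\R^N)$ and almost everywhere. Then $M(u)\leq1$.

Let $w_n:=u_n-u$. The set $\{w_n\neq0\}$ is contained in $\{u_n\neq0\}\cup\{u\neq0,\,u_n=0\}$, and the measure of the last set tends to $0$. So $M(w_n)\leq1+o(1)$, and the quadratic form $B:=T_m-\cR_*T_k$ satisfies $B(w_n)\geq-o(1)$. By weak convergence, $B(u)=\lim_n\big(B(u_n)-B(w_n)\big)\leq0$. Hence $\cR(u)\leq\cR_*$.
\end{proof}

\begin{lemma}\label{lem:Rsym}
Every minimizer $u$ of $\cR$ is radially symmetric about some point.
\end{lemma}

\begin{proof}
In case (a), $u$ minimizes $T_m-\cR_*M(u)^{-\gamma}T_0$ under the constraint $M=M(u)$. We apply Theorem \ref{th:sym} with $F(s)=-\cR_*M(u)^{-\gamma}s^2$ and $G=\chi_{\R\setminus\{0\}}$.

In case (b) we normalize $M(u)=|B_1|$. Then $\Lambda:=T_2(u)/T_1(u)\leq\Lambda(B_1)$. Let $\lambda_1$ be the first Dirichlet eigenvalue of $-\Delta$ in $B_1$, with radial eigenfunction $\phi$, $\|\phi\|_2=1$. We bound $\Lambda(B_1)$ with the trial functions of Payne, P\'olya and Weinberger \cite{PPW}. Let $w\in H^2_0(B_1)$ be the radial function with $\nabla w=x\phi$. Then $T_1(w)=\|x\phi\|_2^2$ and
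$$T_2(w)=\sum_{i=1}^NT_1(x_i\phi)=\lambda_1\|x\phi\|_2^2+N.$$
Also $N/2=-\int_{B_1}\phi\,x\cdot\nabla\phi\,dx\leq\lambda_1^{1/2}\|x\phi\|_2$. Therefore
\begin{equation}\label{eq:PPW}
\Lambda\leq\Lambda(B_1)\leq\Big(1+\frac4N\Big)\lambda_1.
\end{equation}

By Lemma \ref{lem:centre} we can translate $u$ so that $\int_{\{u\neq0\}}\omega\,dx=0$. Let $u_t^i:=u\circ\Phi_t^i$ and $v_i(t):=M(u^i_t)$. As in \eqref{eq:v}, $v_i'(0)=0$ and $\sum_iv_i''(0)=0$. The functions
$$t\mapsto T_2(u_t^i)-\Lambda\big(|B_1|/v_i(t)\big)^{2/N}T_1(u_t^i)$$
are nonnegative and vanish at $0$. Adding their second derivatives at $0$, we get $\cQ_2(u)-\Lambda\cQ_1(u)\geq0$.

The functions $\psi_{il}:=|x|^{-1}\Om_{il}u$ belong to $H^1(\R^N)$ by \eqref{eq:Hardy}. They vanish almost everywhere on $\{u=0\}$, so $M(\psi_{il})\leq|B_1|$. Schwarz symmetrization, that is the Faber--Krahn inequality, gives $T_1(\psi_{il})\geq\lambda_1\|\psi_{il}\|_2^2$. By \eqref{eq:Q1}, \eqref{eq:Q2} and \eqref{eq:PPW},
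$$0\leq\cQ_2(u)-\Lambda\cQ_1(u)\leq-2\big(2(N-5)\lambda_1-(N-3)\Lambda\big)\sum_{i<l}\|\psi_{il}\|_2^2\leq-\frac{2\lambda_1}{N}\big(N^2-11N+12\big)\sum_{i<l}\|\psi_{il}\|_2^2.$$
Since $N^2-11N+12>0$ for $N\geq10$, all the $\psi_{il}$ vanish and $u$ is radial.
\end{proof}

\begin{lemma}\label{lem:Rball}
If $u$ minimizes $\cR$, then $\{u\neq0\}$ is a ball up to a set of measure zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Rsym} we may write $u(x)=U(|x|)$ with $U\in H^m_{\rm loc}(0,\infty)\subset C^{m-1}(0,\infty)$. Let $Z$ be the set of $r>0$ at which $U,U',\dots,U^{(m-1)}$ all vanish. By Rolle's theorem, the zeros of $U$ outside $Z$ are isolated.

Suppose that $(0,\infty)\setminus Z$ has more than one component. Restricting $U$ to one of them, we write $u=u_1+u_2$ with nonzero $u_1,u_2\in H^m(\R^N)$ such that $T_m$, $T_k$ and $M$ are additive. Since $M(u_i)<M(u)$, we obtain
$$T_m(u)\geq\cR_*\sum_{i=1}^2M(u_i)^{-\gamma}T_k(u_i)>\cR_*M(u)^{-\gamma}T_k(u),$$
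a contradiction. So there is a single component $(r_1,r_2)$. Up to a null set, $\{u\neq0\}=\{r_1<|x|<r_2\}$, and therefore $r_2<\infty$.

Suppose that $r_1>0$. Put $R:=(r_2^N-r_1^N)^{1/N}$ and $\sigma(r):=(r^N+r_1^N)^{1/N}$. The map $\sigma:(0,R)\to(r_1,r_2)$ preserves the measure $r^{N-1}dr$. Moreover $\sigma(r)>r$, and $\sigma(r)^2-r^2$ is decreasing. We shall construct $\tilde u\in H_0^m(B_R)$ with $T_m(\tilde u)=T_m(u)$ and $T_k(\tilde u)>T_k(u)$. As $|B_R|=M(u)$, this contradicts minimality.

\smallskip
\noindent{\em Case} (a). Let $D:=r^{-1}\frac{d}{dr}$. For $z=m-\frac N2+\mathrm{i}\tau$ we have $r^mD^mr^z=\prod_{l=0}^{m-1}(z-2l)\,r^{z-m}$, and $\prod_{l=0}^{m-1}|z-2l|^2=p_m(y_0,\tau)$. By \eqref{eq:Mellin} and density, every radial $w=W(|x|)$ in $\cD^{m,2}(\R^N)$ satisfies
\begin{equation}\label{eq:rad}
T_m(w)=|\Sp|\int_0^\infty|r^mD^mW|^2\,r^{N-1}\,dr.
\end{equation}
Put $h:=r^mD^mU$. Taylor's formula at $r_2$, in the variable $r^2/2$, gives
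$$U(r)=(-1)^m\int_r^{r_2}\cK(r,s)h(s)s^{N-1}\,ds,\qquad\cK(r,s):=\frac{(s^2-r^2)^{m-1}}{2^{m-1}(m-1)!}\,s^{2-m-N}.$$
Define $\tilde u(x):=\tilde U(|x|)$, where $\tilde U(r):=0$ for $r\geq R$ and
$$\tilde U(r):=\int_r^R\cK(r,s)\,|h(\sigma(s))|\,s^{N-1}\,ds,\qquad0<r<R.$$
If $|h\circ\sigma|$ is replaced by an element of $C_0^\infty(0,R)$, this formula defines a polynomial in $r^2$ near $0$, and hence an element of $C_0^\infty(B_R)$. Approximating $|h\circ\sigma|$ in $L^2(r^{N-1}dr)$ and using \eqref{eq:rad}, we see that $\tilde u\in H_0^m(B_R)$ and $T_m(\tilde u)=T_m(u)$. The properties of $\sigma$ give $\cK(r,s)>\cK(\sigma(r),\sigma(s))$ for $r<s$. So $\tilde U(r)>|U(\sigma(r))|$ whenever $U(\sigma(r))\neq0$, and $T_0(\tilde u)>T_0(u)$.

\smallskip
\noindent{\em Case} (b). Put $h:=r^{N-1}U'\in H_0^1(r_1,r_2)$. Then
$$T_2(u)=|\Sp|\int_{r_1}^{r_2}|r^{1-N}h'|^2\,r^{N-1}\,dr,\qquad T_1(u)=|\Sp|\int_{r_1}^{r_2}|r^{1-N}h|^2\,r^{N-1}\,dr.$$
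Let $\tilde u$ be the radial function which vanishes for $r\geq R$ and satisfies $r^{N-1}\tilde U'=h\circ\sigma$ on $(0,R)$. We have $r^{1-N}(h\circ\sigma)'=\sigma^{1-N}\,h'\circ\sigma$. Approximating $h$ by elements of $C_0^\infty(r_1,r_2)$, we find that $\tilde u\in H_0^2(B_R)$ and $T_2(\tilde u)=T_2(u)$. Since $r^{1-N}>\sigma(r)^{1-N}$, we also have $T_1(\tilde u)>T_1(u)$.

\smallskip
Thus $r_1=0$ in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:plate}]
Let $\nu(\Om)$ stand for $\Gamma_m(\Om)$ in case (a) and for $\Lambda(\Om)$ in case (b). Every $w\in H_0^m(\Om)$ has $M(w)\leq|\Om|$, so $\nu(\Om)|\Om|^\gamma\geq\cR_*$. By Lemmas \ref{lem:Rex} and \ref{lem:Rball}, there are a ball $B$ and a minimizer $u$ of $\cR$ with $u\in H_0^m(B)$ and $M(u)=|B|$. Hence $\cR_*\geq\nu(B)|B|^\gamma$, and by scaling $\nu(B)|B|^\gamma=\nu(\Om^*)|\Om|^\gamma$. This proves that $\nu(\Om)\geq\nu(\Om^*)$.

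Suppose that equality holds. Since $|\Om|<\infty$, the embedding $H_0^m(\Om)\subset H^k(\R^N)$ is compact, so $\nu(\Om)$ is attained by some $w$. Then
$$\cR_*\leq\cR(w)=\nu(\Om)M(w)^\gamma\leq\nu(\Om)|\Om|^\gamma=\cR_*.$$
So $w$ minimizes $\cR$ and $M(w)=|\Om|$. By Lemma \ref{lem:Rball}, $\Om$ is a ball up to a set of measure zero.
\end{proof}

\end{document}
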